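# Maximum and extremal statistics of the six-vertex height function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the extreme values of the height function of the six-vertex model with weights $\mathbf a=\mathbf b=1$ and $1\le\mathbf c\le2$ in planar domains of diameter $N$ with flat boundary values. The case $\mathbf c=1$ is the uniformly random homomorphism from $\mathbb Z^2$ to $\mathbb Z$. We prove that the maximum is tight around a sequence asymptotic to $\sqrt{2/(\pi\arcsin(\mathbf c/2))}\,\log N$, and we find the exponent of its upper tail. We also show that, on each parity class of levels, every subsequential limit is a randomly shifted Gumbel law with the spatial structure of a Cox process. The proofs rest on a decomposition along nested level lines. They use the recently established convergence to the Gaussian Free Field only in the full plane and without any rate.

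## 1. Introduction

The extreme values of the two-dimensional Discrete Gaussian Free Field (DGFF) are now understood in detail. If the covariance in a square of side $N$ behaves as $g\log(N/|x-y|)$, then the maximum is tight around $2\sqrt g\log N-\frac34\sqrt g\log\log N$ (Bramson and Zeitouni [9]) and converges in law after this centering (Bramson, Ding and Zeitouni [7]). Biskup and Louidor [4, 5, 6] showed that the high peaks form a Cox process with intensity
$$Z(dx)\otimes e^{-\alpha t}dt,\qquad \alpha:=2/\sqrt g,\tag{1.1}$$
identified the random measure $Z$, and described the field around each peak. In [5] they ask what remains of this picture for non-Gaussian lattice models that resemble the free field only at large scales.

For real-valued gradient models with uniformly convex potentials, the leading order of the maximum was found by Belius and Wu [1] and tightness was proved by Schweiger, Wu and Zeitouni [22]. For the integer-valued DGFF at high temperature, Wirth [24] showed that the maximum is of order $\log N$, and Biskup and Huang [3] obtained limit laws in a hierarchical version. These methods do not reach the height functions of critical lattice models, of which the six-vertex model is the basic example.

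A *height function* on $[-N,N]^2\cap\mathbb Z^2$ is an integer-valued function $h$ that changes by exactly one between neighbors. We require it to vanish at the even boundary vertices. A unit square is a *saddle* if $h$ is constant on each of its two diagonals. The six-vertex model assigns to $h$ a probability proportional to
$$\mathbf c^{\,\#\{\text{saddles of }h\}}.\tag{1.2}$$
For $\mathbf c=1$, known as square ice, this is the random homomorphism of Benjamini, Häggström and Mossel [2].

For $1\le\mathbf c\le2$ the field is delocalized, with logarithmic variance; see [10, 11, 12, 15]. In the full plane it converges to the Gaussian Free Field with covariance $-g\log|x-y|$, where
$$g:=\frac1{2\pi\arcsin(\mathbf c/2)}.\tag{1.3}$$
This was proved recently by Duminil-Copin, Kozlowski, Lammers and Manolescu [13] for $\sqrt3\le\mathbf c\le2$, and in the preprint [21] for the whole range. Such a theorem concerns typical fluctuations at finitely many scales. The maximum, by contrast, involves all $\log N$ scales and events of polynomially small probability. To our knowledge, not even its leading constant was known.

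In this article we determine that constant, prove tightness, and establish the structure (1.1) for all limit points.

## 2. Main results

Throughout, $\mathbf c\in[1,2]$ is fixed, $g$ is given by (1.3) and $\alpha:=2/\sqrt g$.

### 2.1 Absolute maximum

We call the odd vertices of $\mathbb Z^2$ *cells* and picture a cell as the diamond spanned by its four neighbors, its *corners*. The sides of these diamonds are called *edges*; they are the even diagonals of the unit squares. Two cells are adjacent if they share an edge $e$, and the segment $e^*$ joining them is then the other diagonal of the same square.

A *domain* is a finite set of cells with connected complement. A *disc* is a connected domain, and its boundary edges form a cycle. The components of a domain are discs. An edge or an even vertex is *inner* to a domain $D$ if all cells containing it belong to $D$.

Let $P_D$ be the following law. The function $h$ vanishes except at the cells and inner vertices of $D$, and it differs by one between each cell of $D$ and each of its corners. Its weight is (1.2), with saddles counted over the inner edges.

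For an even vertex $x$ and real $r\ge1$, the *box* $\Lambda_r(x)$ is the set of cells in $x+[-r,r]^2$, and $\Lambda_r:=\Lambda_r(0)$. Then $P_{\Lambda_N}$ is the model of the introduction. Put
$$U_r(t):=P_{\Lambda_r}(\max|h|\ge t),\qquad m_r:=\max\{t\in\mathbb Z: U_r(t)\ge\tfrac12\}.\tag{2.1}$$
Fix $\delta_\star\in(0,1]$ and domains $D_N$ with $\Lambda_{\delta_\star N}\subseteq D_N\subseteq\Lambda_N$. Let $M_N$ be the maximum of $h$ under $P_{D_N}$.

**Theorem 2.1 (Tightness and tails).** *For each $\epsilon>0$ there are $c,C\in(0,\infty)$ such that*
$$\bigl|m_R-m_r-2\sqrt g\log(R/r)\bigr|\le\epsilon\log(R/r)+C,\qquad 1\le r\le R,\tag{2.2}$$
*and, for all $N$ and all $t\ge0$,*
$$P(M_N\ge m_N+t)\le Ce^{-(\alpha-\epsilon)t},\qquad P(M_N\le m_N-t)\le Ce^{-ct}.\tag{2.3}$$
*Moreover,*
$$\liminf_{N\to\infty}P(M_N\ge m_N+t)\ge c\,e^{-(\alpha+\epsilon)t},\qquad t\ge0.\tag{2.4}$$

Setting $\mathbf c=1$ gives:

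**Corollary 2.2 (Square ice).** *The maximum of a uniformly random height function on $[-N,N]^2\cap\mathbb Z^2$ has bounded variance, and its expectation is $\bigl(\frac{2\sqrt3}\pi+o(1)\bigr)\log N$.*

### 2.2 Extremal statistics

Since $M_N$ is an integer, its limit law should be expected to depend on the subsequence. The next theorem describes all limit points.

**Theorem 2.3 (Cox structure).** *Let $k_N$ be integers with $k_N-m_N$ bounded. Every sequence $N\to\infty$ has a subsequence for which there is a random finite measure $Z$ on $[-1,1]^2$, a.s. non-zero, with the following property. If $A_1,\dots,A_n\subseteq[-1,1]^2$ are disjoint closed sets whose relative boundaries are a.s. $Z$-null, and $t_1,\dots,t_n\in2\mathbb Z$, then along the subsequence*
$$P_{D_N}\bigl(h<k_N+t_i\text{ on }NA_i,\ i=1,\dots,n\bigr)\longrightarrow E\exp\Bigl\{-\sum_{i=1}^ne^{-\alpha t_i}Z(A_i)\Bigr\}.\tag{2.5}$$
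*In particular, $P(M_N<k_N+t)\to E\exp\{-e^{-\alpha t}Z([-1,1]^2)\}$ for $t\in2\mathbb Z$.*

The right side of (2.5) describes the maxima of a Cox process with intensity proportional to (1.1). The odd levels are covered by replacing $k_N$ with $k_N+1$.

### 2.3 Heuristics and outline

The field can be explored from the boundary inwards along nested circuits, across which the height changes by $\pm2$. This produces a tree of discs (Section 3). Along any branch the heights perform a simple random walk that is independent of the shapes of the discs. We know very little about these shapes.

Comparison with the full plane turns the Gaussian limit into exponents for the tree (Section 4). The errors are of the form $e^{\epsilon n}$ after $n$ generations, which is far too crude for a first and second moment proof of tightness.

We therefore never estimate the upper tail directly. A branch that leads to a high point must cross a certain sloped line. Raising this line by $s$ changes the crossing probability by a factor of about $e^{-\mu s}$, whatever the shapes are. The unknown shapes then cancel when we compare the tail at two levels (Section 5). A finer version of this comparison shows that a small disc exceeds level $t+2$ with about $e^{-2\alpha}$ times the probability that it exceeds level $t$. This yields Theorem 2.3 (Section 6).

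Appendix A proves the correlation inequalities we need. Appendix B states the three results that we take from the literature.

### 2.4 Connections and open questions

The percolation representation and its positive association are due to Lis [19], Glazman and Peled [16] and Glazman and Lammers [15]. Monotonicity of $|h|$ appears in [2, 11, 12], and log-concavity for random surfaces goes back to Sheffield [23]. Extremes of nested loops were studied in the continuum by Miller, Watson and Wilson [20]. The idea that tightness follows from steepness of the upper tail is due to Bramson and Zeitouni [8]. The idea that random displacements of the peaks force an exponential intensity is due, in this context, to Biskup and Louidor [4]. Our mechanisms for both are different.

Our results stop short of what is known for the DGFF. We do not identify $Z$, we do not relate the measures for the two parity classes, and we do not find the second-order term of $m_N$ or the shape of the peaks.

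**Conjecture 2.4.** *Formula (2.5) holds for all $t_i\in\mathbb Z$. When $D_N/N$ approximates a Jordan domain, $Z$ is a constant multiple of its critical Liouville measure. For $\mathbf c<2$ we have $m_N=2\sqrt g\log N-\frac34\sqrt g\log\log N+O(1)$.*

## 3. Nested decomposition

The constants $c,C\in(0,\infty)$ may depend on $\mathbf c$, on $\delta_\star$ and on the parameters fixed in each statement, but never on domains or scales. We write $M:=\max h$ and $u_D(t):=P_D(M\ge t)$. A field with law $P_D$ is called *flat* in $D$.

### 3.1 The tree of level lines

Given $h$, we declare each edge open or closed. Edges that are not inner to $D$ are open. An inner edge $e$ is closed if $h$ is not constant on $e$, and open if $h$ is not constant on $e^*$. At a saddle it is open with probability $1/\mathbf c$, independently of other edges. The joint weight is the product, over inner edges, of
$$\mathbf 1\{e\text{ open},\ h\text{ constant on }e\}+(\mathbf c-1)^{\mathbf 1\{h\text{ constant on }e\}}\,\mathbf 1\{e\text{ closed},\ h\text{ constant on }e^*\}.\tag{3.1}$$
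A disc is *fenced* if its boundary edges are open. The height is then constant on its boundary, and we call this value its *level*. The weight of an open edge does not involve $e^*$, which gives the *Markov property*: given that a disc $\Gamma\subseteq D$ is fenced with level $b$, and given the configuration outside it, $h-b$ is flat in $\Gamma$.

Let $O$ be the set of cells that can be reached from the complement of $D$ without crossing an open edge on which $|h|=2$. The components of the complement of $O$ are the *children* of $D$. They are fenced discs of level $\pm2$, and each is strictly smaller than the component of $D$ containing it. A passage from $|h|=1$ to $|h|=3$ between adjacent cells crosses an open edge with $|h|=2$. Hence $|h|\le1$ on $O$, and $|h|\le2$ at the corners of its cells.

The set $O$ is determined by the configuration outside the children. Given that configuration, the children therefore carry independent flat fields, shifted by their levels. Iterating, we obtain a finite tree rooted at $D$. A node $v$ has a disc $D_v$, a generation $|v|$ and a level $S_v\in2\mathbb Z$, with $S_v=0$ at the root. Its *size* $r_v$ is the least radius of a box containing $D_v$.

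To *expand* a node is to reveal its children and the configuration in the node outside them. After any adaptive sequence of expansions, the revealed but unexpanded nodes carry independent flat fields. Any subfamily of these nodes forms the components of a domain. We write $\mathcal F_n$ for the information obtained by expanding the generations before $n$.

For $a\in2\mathbb N$, let $\mathcal G_a$ be the information obtained by expanding nodes until all remaining ones have level $a$, and let $D^a$ be the union of the remaining nodes. Outside $D^a$ we have $h\le a$.

Let $W$ be the simple random walk with steps $\pm2$, and put $w(\lambda):=\cosh2\lambda$. Every $P_D$ is invariant under $h\mapsto-h$. Induction on $n$ therefore gives, for $f,\varphi\ge0$,
$$E\sum_{|v|=n}f(D_v)\,\varphi(S_{v_1},\dots,S_{v_n})=E\Bigl[\sum_{|v|=n}f(D_v)\Bigr]\,E\varphi(W_1,\dots,W_n),\tag{3.2}$$
where $v_1,\dots,v_n=v$ is the branch leading to $v$.

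### 3.2 Basic tools

The next four lemmas are proved in Appendix A.

**Lemma 3.1 (Monotonicity).** *If $D\subseteq D'$, then $|h|$ under $P_D$ is stochastically dominated by $|h|$ under $P_{D'}$. Also $E_De^{\langle h,\rho\rangle}\le E_{D'}e^{\langle h,\rho\rangle}$ for all $\rho\ge0$.*

**Lemma 3.2 (Raising the level).** *For each $b\in2\mathbb N$ there are $p>0$ and $n_0$ such that the following holds. If $n\ge n_0$ and $D\supseteq\Lambda_{2n}(x)$, then with $P_D$-probability at least $p$ some node of level $b$ contains $\Lambda_{n-1}(x)$.*

**Lemma 3.3 (Fences).** *There is $\kappa>0$ such that, for every domain $D$, even $x$ and $1\le r\le R$, with $P_D$-probability at least $1-C(r/R)^\kappa$ there is a fenced disc $\Gamma$ with $\Lambda_r(x)\subseteq\Gamma\subseteq\Lambda_R(x)$.*

Here $\Gamma$ need not lie in $D$. For the last lemma, let $p_{D,x}(t)$ be the $P_D$-probability that $M=t$ and $x$ is the lexicographically first maximizer.

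**Lemma 3.4 (Log-concavity).** *If $X=\langle h,\nu\rangle$ with $\|\nu\|_1\le2$, then $P_D(X\ge2s+4)\le2P_D(X\ge s)^2$ for all $s$. Each of the functions $\varphi(t)=P_D(M\le t)$ and $\varphi(t)=p_{D,x}(t)$ satisfies $\varphi(t-2)\varphi(t+2)\le\varphi(t)^2$ for integers $t\ge3$.*

Let $\mathcal B_r:=\{\Lambda_r(x):x\in2\lfloor r\rfloor\mathbb Z^2\}$, a cover of the plane with bounded overlap. By Lemma 3.1, $U_r$ and $m_r$ are non-decreasing in $r$, and $u_D\le U_r$ whenever $D$ fits in a box of radius $r$. If $D$ contains $J$ boxes of $\mathcal B_r$, we can compare it with $cJ$ well-separated ones to get
$$2u_D(t)\ge P_D(\max|h|\ge t)\ge1-(1-U_r(t))^{cJ}\ge c\min\{1,JU_r(t)\}.\tag{3.3}$$

### 3.3 Decoupling a box

For a box $B$, let $\tau_B$ be the generation and $S_B$ the level of the last node containing $B$. By convention, the root contains every box. Then $\tau_B+1$ is a stopping time.

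**Lemma 3.5.** *For each $\delta\in(0,1)$ there is a power of two $K_\delta$ with the following properties. Given a domain $D$ and a box $B=\Lambda_r(x)$, let $T_B$ be the least $j\ge1$ such that all nodes of generation $\tau_B+j$ meeting $B$ lie in $\Lambda_{K_\delta r}(x)$.*

1. *$P_D(T_B>j\mid\mathcal F_{\tau_B+1})\le\delta^{j-1}$ for $j\ge1$.*
2. *On $x+[-r,r]^2$ we have $|h-S_B-h'|\le2T_B$. Here, given $\mathcal F_{\tau_B+T_B}$, the field $h'$ is flat in a domain contained in $\Lambda_{K_\delta r}(x)$.*
3. *Put $r^-:=\max\{1,r/2K_\delta\}$. If a node $v$ of size at least $r$ meets $B'\in\mathcal B_{r^-}$, then $i:=(|v|-\tau_{B'})^+\le T_{B'}+C$. The ancestor of $v$ of generation $|v|-i$ contains $B'$ and has level at least $S_v-2i$.*

*Proof.* Let $n>\tau_B$, and let $G$ be the union of the nodes of generation $n$. Since $B$ is connected, $B\not\subseteq G$. Apply Lemma 3.3 to the flat field in $G$. For $K_\delta$ large, with probability at least $1-\delta$ there is a fenced disc $\Gamma$ between $B$ and $\Lambda_{K_\delta r}(x)$.

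The complement of $G$ is connected and meets $\Gamma$. So some boundary edge of $\Gamma$ borders a cell outside $G$, and the flat field vanishes on the whole cycle $\partial\Gamma$. This cycle avoids the boundaries of the children of $G$, where that field is $\pm2$, and it is not contained in a child. Hence every child that meets $B$ lies in $\Gamma$. This proves (1).

For (2), take for $h'$ the flat field in the union of the nodes of generation $\tau_B+T_B$ that meet $B$. These nodes descend from the last node containing $B$, and levels change by two per generation.

For (3), if $r\ge2K_\delta$, then the nodes of generation at least $\tau_{B'}+T_{B'}$ meeting $B'$ have size less than $r$. If $r<2K_\delta$, these nodes lie in a box of radius $K_\delta$, and so they have boundedly many further generations. The last claim is immediate. $\square$

## 4. Gaussian exponents

Fix a smooth probability density $\rho$ supported in $\{1/4<|y|_\infty<1/2\}$. Define probability measures $\rho_r$ on $\mathbb Z^2\cap[-r,r]^2$ by $\langle h,\rho_r\rangle:=\int h(\lfloor ry\rfloor)\rho(y)\,dy$. Put
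$$X_{r,K}:=\langle h,\rho_r-\rho_{Kr}\rangle,\qquad y_\lambda(R,r):=E_{\Lambda_R}e^{\lambda\langle h,\rho_r\rangle}.$$
Under the full-plane measure $\mathbb P$, Theorem B.1 shows that $X_{r,K}$ converges in law, as $r\to\infty$, to a centered normal variable with variance $\sigma_K^2=g\log K+O(1)$.

### 4.1 Exponential moments

**Lemma 4.1.** *For $\lambda>0$ and $K\ge1$, we have $\mathbb Ee^{\lambda X_{r,K}}\to e^{\lambda^2\sigma_K^2/2}$ as $r\to\infty$.*

*Proof.* The first inequality of Lemma 3.4 passes to $\mathbb P$. Iterating it gives
$$2\,\mathbb P\bigl(X_{r,K}\ge2^j(s+4)-4\bigr)\le\bigl(2\,\mathbb P(X_{r,K}\ge s)\bigr)^{2^j}.$$
The limit law has Gaussian tails, so there is $s$ with $2\mathbb P(X_{r,K}\ge s)\le e^{-4\lambda(s+4)}$ for all large $r$. Then $\mathbb P(X_{r,K}\ge z)\le e^{-2\lambda z}$ for $z\ge s$, which gives uniform integrability. $\square$

**Proposition 4.2.** *Let $\lambda,\epsilon>0$.*

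1. *For all $1\le r\le R$, we have $y_\lambda(R,r)\le C(R/r)^{g\lambda^2/2+\epsilon}$.*
2. *If $K$ is large and $r\ge r_0(K)$, then $y_\lambda(Kr,r)\ge K^{g\lambda^2/2-\epsilon}$.*
3. *If $B=\Lambda_r(x)$ and $D\subseteq\Lambda_R(x)$ with $R\ge r$, then*
$$w(\lambda)^nP_D(\tau_B\ge n)+E_De^{\lambda S_B}\le C(R/r)^{g\lambda^2/2+\epsilon},\qquad n\ge0.\tag{4.1}$$

*Proof.* We first bound $y_\lambda(Kr,r)$ for fixed $K$. Let $R:=Kr$, and work in $\Lambda_n$ with $n$ very large. By Lemma 3.3 there is a constant $K_0\ge2$ such that, with probability at least $1/2$, there is a fenced disc between $\Lambda_R$ and $\Lambda_{K_0R}$. Call this event $A$, and let $b$ be the level of the largest such disc.

This disc is determined by the configuration outside it, and $\rho_{8K_0R}$ is supported outside it. The Markov property, Lemma 3.1 and symmetry give
$$Ee^{\lambda X_{r,8K_0K}}\ge y_\lambda(R,r)\,E\bigl[\mathbf 1_A\cosh\lambda\bigl(b-\langle h,\rho_{8K_0R}\rangle\bigr)\bigr]\ge\tfrac12y_\lambda(R,r).$$
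Letting $n\to\infty$ and using Lemma 4.1, we get
$$\limsup_{r\to\infty}y_\lambda(Kr,r)\le CK^{g\lambda^2/2},\qquad\sup_{r\ge1}y_\lambda(Kr,r)<\infty.\tag{4.2}$$

Next let $B=\Lambda_r$ and $D\subseteq\Lambda_R$. A flat field has mean zero, so (3.2) and Jensen's inequality give
$$w(\lambda)^nP_D(\tau_B\ge n)=E_D\sum_{|v|=n,\ D_v\supseteq B}e^{\lambda S_v}\le E_De^{\lambda\langle h,\rho_r\rangle}\le y_\lambda(R,r).$$
Consequently, for $\lambda'>\lambda$,
$$E_De^{\lambda S_B}\le\sum_nw(\lambda)^nP_D(\tau_B\ge n)\le Cy_{\lambda'}(R,r).\tag{4.3}$$
Thus (3) follows from (1).

For (1), apply Lemma 3.5 to $B=\Lambda_{R/K}$, with $\delta e^{2\lambda}\le1/2$. When $r\le R/K$, it gives, together with (4.3),
$$y_\lambda(R,r)\le C\,y_{\lambda'}(R,R/K)\,y_\lambda(K_\delta R/K,r),$$
where $C$ does not depend on $K$. Choose $\lambda'$ close to $\lambda$ and then $K$ large. By (4.2), the product of the first two factors is at most $(K/K_\delta)^{g\lambda^2/2+\epsilon}$ once $R/K\ge r_0$. Iterate until $R<K\max\{r,r_0\}$, and bound the remaining factor by (4.2).

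For (2), let $\lambda_1<\lambda$ and apply Lemma 3.5 to $B=\Lambda_{Kr}$ in $\Lambda_n$, with $\delta$ small. Then $X_{r,K}\le4T_B+\langle h',\rho_r-\rho_{Kr}\rangle$. Use Hölder's inequality with exponent $\lambda/\lambda_1$, and bound the factor involving $\rho_{Kr}$ by symmetry and (4.2). After letting $n\to\infty$,
$$\mathbb Ee^{\lambda_1X_{r,K}}\le C\,y_\lambda(K_\delta Kr,r)^{\lambda_1/\lambda}.$$
Lemma 4.1 gives the claim when $\lambda_1$ is close to $\lambda$. $\square$

### 4.2 Large nodes and growth

Let $\mathcal N_r(n,S)$ be the number of boxes of $\mathcal B_r$ that meet a node of generation $n$, level at least $S$ and size at least $r$.

**Lemma 4.3.** *Let $\lambda,\epsilon>0$ and $\mu\ge0$. If $D\subseteq\Lambda_R$ and $1\le r\le R$, then*
$$E_D\,\mathcal N_r(n,S)\le C(R/r)^{2+g\lambda^2/2+\epsilon}\,e^{-\mu S}\bigl(w(\mu)/w(\lambda)\bigr)^n.$$

*Proof.* By Lemma 3.5(1,3) and (3.2), the expectation is at most
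$$C\sum_B\sum_{i=0}^n\delta^i\,P_D(\tau_B\ge n-i)\,P(W_{n-i}\ge S-2i),$$
where $B$ runs over the $O((R/r)^2)$ boxes of $\mathcal B_{r^-}$ that meet $\Lambda_R$. Apply (4.1) and the exponential Chebyshev inequality, with $\delta e^{2\mu}w(\lambda)\le1/2$. $\square$

**Proposition 4.4.** *Let $\gamma,\epsilon>0$. If $K$ is large and $r\ge r_0(K)$, then for all $t$,*
$$U_{Kr}(t+\gamma\log K)\ge K^{2-\gamma^2/2g-\epsilon}\min\{U_r(t),K^{-2}\}.\tag{4.4}$$

*Proof.* Work in $D=\Lambda_{2Kr}$, and let $B\in\mathcal B_r$ have its center in $[-Kr,Kr]^2$. Lemmas 3.1 and 3.5 and (4.2) give $y_\lambda(Kr,r)\le CEe^{\lambda S_B}$. By Proposition 4.2, for each $\lambda>0$,
$$Ee^{\lambda S_B}=K^{g\lambda^2/2+o(1)}$$
as $r\to\infty$ followed by $K\to\infty$.

Take $\lambda=(\gamma+\beta)/g$ with $\beta>0$ small. Apply Chebyshev's inequality with the exponents $\lambda\pm\beta/g$. It shows that the event $S_B/\log K\notin[\gamma,\gamma+2\beta]$ contributes a fraction at most $K^{-\beta^2/2g+o(1)}$ of this expectation. Hence $P(S_B\ge\gamma\log K)\ge K^{-\gamma^2/2g-\epsilon}$.

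Let $a$ be the largest even integer not exceeding $\gamma\log K$, and let $J$ be the number of boxes of $\mathcal B_r$ contained in $D^a$. Then $J\le CK^2$ and $EJ\ge cK^{2-\gamma^2/2g-\epsilon}$. Conditioning on $\mathcal G_a$ and using (3.3),
$$U_{2Kr}(t+a)\ge cE\min\{1,JU_r(t)\}\ge c\,EJ\,\min\{U_r(t),K^{-2}\}.$$
The constants and the factor two in the radius are absorbed by adjusting $\gamma$ and $\epsilon$. $\square$

**Corollary 4.5.** *For each $\gamma<2\sqrt g$ there are $\delta_0,\vartheta>0$ such that $U_R(t)\le\delta_0$ implies*
$$U_r\bigl(t+C-\gamma\log(R/r)\bigr)\le C\,U_R(t)\,(r/R)^\vartheta,\qquad1\le r\le R.\tag{4.5}$$

*Proof.* Choose $K$ so that the prefactor in (4.4) is at least two, and put $\delta_0:=K^{-2}$. Induction gives $U_{RK^{-j}}(t-j\gamma\log K)\le2^{-j}U_R(t)$ as long as $RK^{-j}\ge r_0$. Now use monotonicity in the radius. $\square$

## 5. Tightness of the maximum

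### 5.1 Upper tail

We start with a comparison of first-passage probabilities, based on the cycle lemma [14].

**Lemma 5.1.** *Let $\mu>0$ be such that $\eta:=2\tanh2\mu$ is rational, and let $\Theta_s:=\min\{n:W_n\ge2+s+\eta n\}$. Then for $s\in4\mathbb N$ and all $n,S$,*
$$P(\Theta_s=n,\,W_n=S+s)\le C(1+s)e^{-\mu s}\,P(\Theta_0=n,\,W_n=S).$$

*Proof.* Assume the left side is positive. The walk $Y_j:=W_j-\eta j$ takes values in $q^{-1}\mathbb Z$ for some integer $q$, and $y:=S-\eta n\in[2,4-\eta)$.

On the event on the left, $Y_n=y+s$ is a strict record. If we extend the steps periodically, the strict records gain $y+s$ per period, and each gains at least $1/q$. So at most $q(y+s)$ of the $n$ cyclic shifts of the steps end in a strict record. The left side is therefore at most $q(4+s)n^{-1}P(W_n=S+s)$.

If $W_{n-1}=S-2$, then $Y_{n-1}\in(0,2)$. Some cyclic shift of the first $n-1$ steps makes $Y_{n-1}$ the running maximum. Appending an upward step, we get
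$$P(\Theta_0=n,\,W_n=S)\ge\frac1{2n}P(W_{n-1}=S-2)\ge\frac1{2n}P(W_n=S).$$
Finally, whenever $P(W_n=S')>0$,
$$\frac{P(W_n=S'+4)}{P(W_n=S')}=\frac{2n-S'}{2n+S'+4}.\tag{5.1}$$
For $S'\ge\eta n$ this is at most $\frac{2-\eta}{2+\eta}=e^{-4\mu}$. $\square$

**Proposition 5.2.** *For each $\mu\in(0,\alpha)$ there is $\delta\in(0,1/2)$ such that $t_R:=\min\{t\in\mathbb Z:U_R(t)\le\delta\}$ satisfies $U_R(t_R+s)\le Ce^{-\mu s}$ for all $R\ge1$ and $s\ge0$.*

*Proof.* We may assume that $\eta=2\tanh2\mu$ is rational, and we may allow an extra factor $1+s$. The function $\log w$ is strictly convex with slope $\eta$ at $\mu$. Hence $\Delta:=\log(w(\alpha)/w(\mu))>\eta(\alpha-\mu)$. Since $4/(2\sqrt g)=\alpha$, we can fix $\gamma<2\sqrt g$ and $\epsilon>0$ with
$$(4+\epsilon)/\gamma<\mu+\Delta/\eta.\tag{5.2}$$

We work in $\Lambda_R$. Put $\ell(S):=Re^{-S/\gamma}$. Call a node *good* if $r_v\le\ell(S_v)$ and *bad* otherwise; bad nodes have level at least $2$. We apply Lemma 4.3 with $\lambda=\alpha$, noting that $g\alpha^2/2=2$. By (5.2),
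$$\Sigma(s):=\sum_{S\in2\mathbb N}\ \sum_{n\ge(S-4)/\eta}E\,\mathcal N_{\ell(S)\vee1}(n,S+s)\le Ce^{-\mu s}.\tag{5.3}$$

Let $t:=t_R+C_1$, with $C_1$ large and $\delta$ small. The case $r=1$ of (4.5) gives $t-2>\gamma\log R$. Let $\mathcal L_s$ be the set of nodes that are the first on their branch to satisfy $S_v\ge2+s+\eta|v|$.

*Step 1: comparison of two levels.* Let $s\in4\mathbb N$, and suppose $M\ge t+s$. Follow the branch containing a cell at which, or at a corner of which, the maximum is attained.

If this branch misses $\mathcal L_s$, its last node has level $S+s$ with $t-2\le S<2+\eta|v|$. Then $\ell(S)<1$, and this event is counted in (5.3). So is the event that the branch meets $\mathcal L_s$ in a node with $r_v>\ell(S_v-s)$. In the remaining case we use (3.2) and obtain
$$u_{\Lambda_R}(t+s)\le\Sigma(s)+\sum_{n,S}P(\Theta_s=n,\,W_n=S+s)\,G_n(S),$$
where
$$G_n(S):=E\sum_{|v|=n}\mathbf 1\{r_v\le\ell(S)\}\,u_{D_v}(t-S).$$

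Say that a node *succeeds* if $h\ge t$ somewhere in it. Let $\mathsf N$ be the number of good nodes of $\mathcal L_0$ that succeed. By (3.2) again, $E\mathsf N=\sum_{n,S}P(\Theta_0=n,W_n=S)G_n(S)$. Lemma 5.1 therefore gives
$$u_{\Lambda_R}(t+s)\le Ce^{-\mu s}+C(1+s)e^{-\mu s}\,E\mathsf N.\tag{5.4}$$

*Step 2: $E\mathsf N\le C$.* We sort the nodes counted by $\mathsf N$ according to their last bad ancestor. For $S\in2\mathbb N$, $n\ge0$ and $B\in\mathcal B_{\ell(S)\vee1}$, consider the family of good nodes that meet $B$ and have a bad parent of generation $n$ and level $S$. We require that the branch up to and including this parent misses $\mathcal L_0$. Consider also the family consisting of the root alone.

Each node counted by $\mathsf N$ is reached from one of these families through good nodes only. By (5.3), the expected number of non-empty families is at most $1+\Sigma(0)$. It thus suffices to show that a non-empty family $\mathcal C$ contributes at most $2$ in conditional expectation, given the generations up to its own.

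Run a depth-first search, with $\mathcal C$ as the initial stack. If the current node is in $\mathcal L_0$, reveal whether it succeeds. Otherwise expand it and put its good children on the stack. Just after a success at $v$, the stack holds members of $\mathcal C$ and children of good ancestors of $v$. They carry independent flat fields. We bound the probability that one of them succeeds.

The members of $\mathcal C$ have level at most $S+2$ and lie in one box of radius $\min\{R,C\ell(S)\}$. By (4.5), they contribute at most $C\delta$ once $C_1$ is large.

Next take the good ancestors of $v$ with size in $(2^{-j-1}R,2^{-j}R]$. They are nested, so their children lie in one box of radius $2^{-j}R$. These children have level at most $\gamma(j+1)\log2+2$. By (4.5), they contribute at most $C\delta2^{-\vartheta j}$.

For $\delta$ small the sum of all these bounds is at most $1/2$. So each success is followed by another with conditional probability at most $1/2$, which completes Step 2. The claim follows from (5.4) and $U_R\le2u_{\Lambda_R}$. $\square$

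### 5.2 Centering sequence

*Proof of Theorem 2.1.* Fix $0<\nu<\mu<\alpha$, and let $\delta$ and $t_r$ be as in Proposition 5.2. Cover $\Lambda_R$ by $O((R/r)^2)$ boxes of radius $r/K$, where $K$ is the constant of Lemma 3.5 for a sufficiently small parameter. For $K\le r\le R$, that lemma, (4.1) and Proposition 5.2 give
$$E_{\Lambda_R}e^{\nu M}\le C(R/r)^{2+g\nu^2/2+\epsilon}\,e^{\nu t_r}.$$
Therefore
$$t_R\le t_r+\nu^{-1}(2+g\nu^2/2+\epsilon)\log(R/r)+C,\tag{5.5}$$
and this extends to all $1\le r\le R$.

Since $U_r(t_r-1)>\delta$, inequality (3.3) shows that $m_{Lr}\ge t_r-1$ for some constant $L$. With (5.5) this gives $t_R-C\le m_R\le t_R$. We conclude that, for every $\mu\in(0,\alpha)$,
$$U_R(m_R+s)\le Ce^{-\mu s},\qquad R\ge1,\ s\in\mathbb R.\tag{5.6}$$

The coefficient in (5.5) tends to $2\sqrt g$ as $\nu\uparrow\alpha$ and $\epsilon\downarrow0$. This proves the upper bound on $m_R-m_r$ in (2.2). The lower bound follows from (4.5) with $t=m_R+C$.

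The first bound in (2.3) follows from (5.6). For the second, let $F(t):=P(M_N\le t)$. Lemma 3.1 gives $F(m_{\delta_\star N}-1)\le3/4$, and $F(m_N+C)\ge7/8$ for $C$ large. By (2.2) these two levels are a bounded distance apart. So $F(t-2)\le(1-c)F(t)$ for some $t$ within a bounded distance of $m_N$. By Lemma 3.4 this persists as $t$ decreases in steps of two, which gives the exponential bound.

Finally, take $\gamma>2\sqrt g$ and iterate (4.4), starting from $U_r(m_r)\ge1/2$. For $r\ge r_0$,
$$U_{K^jr}(m_r+j\gamma\log K)\ge K^{-j(\gamma^2/2g-2+\epsilon)-2}.$$
By (2.2), the level on the left exceeds $m_{K^jr}$ by at least $j(\gamma-2\sqrt g-\epsilon)\log K-C$. Let $\epsilon\downarrow0$ and then $\gamma\downarrow2\sqrt g$. The ratio of the two rates tends to $\alpha$. So for each $\alpha'>\alpha$ there is $c>0$ with
$$\liminf_{R\to\infty}U_R(m_R+s)\ge ce^{-\alpha's},\qquad s\ge0.\tag{5.7}$$
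Since $2u_{D_N}\ge U_{\delta_\star N}$, this proves (2.4). $\square$

## 6. Limit extremal statistics

### 6.1 A ratio estimate

The following estimate holds for domains of any shape.

**Proposition 6.1.** *For each $\epsilon>0$ there are $\beta>\alpha$ and $V_0$ such that the following holds. If $D\subseteq\Lambda_R$, $t\in\mathbb Z$ and $V:=t-m_R\ge V_0$, then*
$$\bigl|u_D(t+2)-e^{-2\alpha}u_D(t)\bigr|\le\epsilon\,u_D(t)+Ce^{-\beta V}.$$

*Proof.* It suffices to prove this with a fixed multiple of $\epsilon$ in place of $\epsilon$. Write $p_x:=p_{D,x}$ and $f(t):=P_D(M=t)=\sum_xp_x(t)$. Let $n:=\lfloor V/8\rfloor$, and put
$$b_x(s):=E\sum_{|v|=n}p_{D_v,x}(s),\qquad\tilde p_x(t'):=\sum_SP(W_n=S)\,b_x(t'-S).$$
A maximum of height $t'\ge t$ is attained inside a node of generation $n$. Given $\mathcal F_n$, the other nodes stay below $t$ with probability at least $1-U_R(t-2n)$. By (3.2) and (5.6), for $V$ large,
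$$(1-\epsilon)\tilde p_x(t')\le p_x(t')\le\tilde p_x(t'),\qquad t'\ge t.\tag{6.1}$$

Next we bound $b(s):=\sum_xb_x(s)\le E\sum_{|v|=n}u_{D_v}(s)$ when $s-m_R$ is large. Fix $\lambda<\alpha$. Choose $\mu\in(\lambda,\alpha)$ and $\gamma<2\sqrt g$ with $\mu\gamma>2+g\lambda^2/2$.

For dyadic $r$, the nodes of size in $[r,2r)$ that meet a given box of $\mathcal B_r$ lie in a box of radius $5r$. They are conditionally independent, so the sum of their values $u_{D_v}(s)$ is at most $2U_{5r}(s)$. By (5.6) and (2.2), this is at most $Ce^{-\mu(s-m_R)}(r/R)^{\mu\gamma}$. Count the boxes by Lemma 4.3, with no restriction on the level, and sum over $r$. This gives
$$b(s)\le Cw(\lambda)^{-n}e^{-\mu(s-m_R)}.\tag{6.2}$$

Call $S$ *typical* if $|S/n-2\tanh2\alpha|\le\epsilon$. For typical $S$ and large $n$, the ratio (5.1) at $S'=S$ equals $e^{-4\alpha}+O(\epsilon)$. For the other values we use (6.2) and Hoeffding's inequality for the walk tilted by $e^{\mu W_n}$. If $\lambda$ is close enough to $\alpha$, then
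$$\sum_{S\text{ atypical}}\bigl[P(W_n=S)+P(W_n=S+4)\bigr]b(t-S)\le Ce^{-\mu V}\Bigl(\frac{w(\mu)}{w(\lambda)}\Bigr)^ne^{-c\epsilon^2n}\le Ce^{-\beta V}$$
for some $\beta>\alpha$. Combining this with (6.1),
$$d(t):=\sum_x\bigl|p_x(t+4)-e^{-4\alpha}p_x(t)\bigr|\le C\epsilon\bigl[f(t)+f(t+4)\bigr]+Ce^{-\beta V},\tag{6.3}$$
where the constant multiplying $\epsilon$ does not depend on $\epsilon$.

It remains to pass from steps of four to steps of two. By Lemma 3.4,
$$p_x(t+2)\ge\sqrt{p_x(t)p_x(t+4)}\ge\min\{e^{-2\alpha}p_x(t),\,e^{2\alpha}p_x(t+4)\}.$$
Summing over $x$ gives $f(t+2)\ge e^{-2\alpha}f(t)-e^{2\alpha}d(t)$. Apply this also at $t+2$, and use $f(t+4)\le e^{-4\alpha}f(t)+d(t)$. We obtain
$$|f(t+2)-e^{-2\alpha}f(t)|\le C\bigl[d(t)+d(t+2)\bigr].$$
Sum over all levels from $t$ upwards and use (6.3). $\square$

### 6.2 Choice of an intermediate level

We will apply Proposition 6.1 to pieces of $D^a$ under $P_{D_N}$, and so we must show that the additive errors are negligible. For even $a$ and $r=2^j\le N$, put
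$$V(a,r):=m_N-m_r-a.$$
For $a>0$, let $I(a,r)$ be the number of boxes of $\mathcal B_r$ that meet a component of $D^a$ of size at least $r$. Define
$$\Sigma_{a,\beta}:=\sum_rI(a,r)\,e^{-\beta V(a,r)}.$$

**Proposition 6.2.** *There are $a_N\in2\mathbb N$ with $a_N=o(\log N)$ such that $\Sigma_{a_N,\beta}\to0$ in probability for every $\beta>\alpha$.*

*Proof.* Fix $\beta\in(\alpha,3\alpha/2)$. Let $J(a,r)$ be the number of boxes of $\mathcal B_r$ contained in $D^a$, and let $\Xi_a:=\sum_rJ(a,r)e^{-\beta V(a,r)}$. For $a\le0$ we let $J(a,r)$ count all boxes meeting $\Lambda_N$, so that $\Xi_a\le C$ by (2.2).

*Step 1: moments of $J$.* Fix $a>0$ and let $N$ be large. The constants below do not depend on $a$. Write $J=J(a,r)$ and $V=V(a,r)$. If $V\ge2a$, then $J\le C(N/r)^2\le Ce^{\alpha V}$ by (2.2).

If $V<2a$, then $N/r$ and $J$ are bounded in terms of $a$. Choose $\alpha'\in(\alpha,\beta)$ and $\mu<\alpha$ with $\mu/\alpha'>3/4$. On $\{J\ge z\}$, with $z\ge1$, the bounds (3.3) and (5.7) show that $M\ge a+m_r+(\log z)/\alpha'$ has conditional probability at least $c$ given $\mathcal G_a$. By (5.6),
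$$P(J\ge z)\le Ce^{\mu V}z^{-\mu/\alpha'}.\tag{6.4}$$
Thus $EJ^{1/2}\le Ce^{\alpha'V/2}$ for $V\ge0$, and $EJ^{1/2}\le Ce^{\mu V}$ for $V<0$. In all cases,
$$E\bigl[(Je^{-\beta V})^{1/2}\bigr]\le Ce^{-c|V|}.$$
By (2.2), each unit interval contains $V(a,r)$ for boundedly many $r$. Hence $\limsup_NE\,\Xi_a^{1/2}\le C$.

Let $\iota_a$ be the largest integer radius of a box contained in $D^a$. Put $Y_a:=a+m_{\iota_a}-m_N$, with $Y_a:=-\infty$ if there is no such box. If $J\ge1$, then $Y_a\ge-V$. By (6.4) and Hölder's inequality, for every $V_0$ and all large $N$,
$$E\,\Xi_a^{1/2}\le Ce^{-cV_0}+C(V_0)\,P(Y_a\ge-V_0)^{1/3}.\tag{6.5}$$

*Step 2: $Y_a$ is very negative for most $a$.* Given $x>0$, let $a^*$ be the first $a$ with $Y_a\ge x$. On $\{a^*<\infty\}$, the event $M\ge m_N+x$ has conditional probability at least $1/4$ given $\mathcal G_{a^*}$. So $P(a^*<\infty)\le Ce^{-\mu x}$.

Fix $A$. On $\{Y_a\ge-V_0\}$ with $a\le A$, the radius $\iota_a$ tends to infinity with $N$. Apply Lemma 3.2 in $D^a$. With conditional probability at least $p$, the domain $D^{a+b}$ contains a box of radius $\iota_a/4$, and then $Y_{a+b}\ge Y_a+b-C$. Choose $b=b(x,V_0)$ so that this is at least $x$. Then
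$$p\,P(Y_a\ge-V_0,\ a^*>a)\le P(a<a^*\le a+b).$$
Summing over $a\le A$ gives $\sum_{a\le A}P(Y_a\ge-V_0)\le b/p+CAe^{-\mu x}$ for large $N$. Insert this in (6.5), and let $A$, $x$ and $V_0$ tend to infinity in this order. We get
$$\lim_{A\to\infty}\limsup_{N\to\infty}\frac1A\sum_{a\in2\mathbb N,\ a\le A}E\,\Xi_a^{1/2}=0.\tag{6.6}$$

*Step 3: from $J$ to $I$.* By Lemma 3.5(3), $I(a,r)\le C\sum_{i\ge0}J_i$. Here $J_i$ is the number of boxes $B$ counted by $J(a-2i,r^-)$ for which $T_B\ge i-C$. By Lemma 3.5(1), applied in the node of level $a-2i$ containing $B$,
$$E[J_i\mid\mathcal G_{a-2i}]\le C\delta^iJ(a-2i,r^-),$$
where the conditioning is trivial if $a-2i\le0$. Also $V(a-2i,r^-)\le V(a,r)+2i+C$. Choose $\delta e^{2\beta}\le1/2$. Subadditivity and concavity of the square root give
$$E\,\Sigma_{a,\beta}^{1/2}\le C\sum_{i\ge0}2^{-i/2}\,E\,\Xi_{a-2i}^{1/2}.$$
So (6.6) holds with $\Sigma_{a,\beta}$ in place of $\Xi_a$.

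A diagonal argument now yields $\beta_N\downarrow\alpha$ and $a_N=o(\log N)$ such that $\Sigma_{a_N,\beta_N}\to0$ in probability. When this sum is less than one, all its non-zero terms have $V>0$, and so it decreases as $\beta$ increases. $\square$

### 6.3 Proof of Theorem 2.3

Let $a=a_N$. Assign each component of $D^a$ with size in $[r,2r)$, where $r$ is dyadic, to a box of $\mathcal B_r$ that it meets. The components assigned to the same box form a domain $G$, which lies in a box of radius $5r$. Put $V_G:=V(a,r)$, and choose a cell $x_G\in G$.

Proposition 6.2 gives $\sum_Ge^{-\beta V_G}\to0$ in probability for every $\beta>\alpha$. In particular $\min_GV_G\to\infty$ in probability. By (2.2), the diameters of the sets $G$ are then $o(N)$, uniformly in $G$.

For $t\in2\mathbb Z$ define
$$q_G(t):=u_G(k_N+t-a),\qquad Z_N^t:=e^{\alpha t}\sum_Gq_G(t)\,\delta_{x_G/N}.$$
By (5.6), $\max_Gq_G(t)\to0$ in probability. By Proposition 6.1, for every $\epsilon>0$,
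$$\|Z_N^{t+2}-Z_N^t\|\le\epsilon\|Z_N^t\|+o(1)\quad\text{in probability},\tag{6.7}$$
where $\|\cdot\|$ is the total variation norm.

Given $\mathcal G_a$, the fields in the sets $G$ are independent, and $h\le a<k_N+t$ elsewhere. Hence
$$P(M_N<k_N+t\mid\mathcal G_a)=\prod_G(1-q_G(t))\le\exp\{-e^{-\alpha t}\|Z_N^t\|\}.$$
By (2.3), it follows that $P(\|Z_N^t\|\ge e^{\alpha t})$ is small for large $t$, uniformly in large $N$. Iterating (6.7), we see that $\|Z_N^0\|$ is tight and that $\|Z_N^t-Z_N^0\|\to0$ in probability for every $t\in2\mathbb Z$.

Pass to a subsequence along which $Z_N^0$ converges in law to a measure $Z$. The conditional probability of the event in (2.5) lies between two products of the form
$$\prod_i\ \prod_{G:\ x_G/N\in A_i'}(1-q_G(t_i)).$$
Here $A_i'$ is a small enlargement of $A_i$ for the lower bound and a small shrinking of $A_i$ for the upper bound. Since $\max_Gq_G(t_i)\to0$ and the boundaries of the $A_i$ are $Z$-null, taking expectations gives (2.5).

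Finally, $P(Z=0)\le\lim_NP(M_N<k_N+t)$ for every even $t$. By (2.3), the right side tends to zero as $t\to-\infty$. $\square$

## Appendix A: Correlation inequalities and fences

The arguments for Lemmas 3.1 and 3.3 follow [12, 15, 16, 19]. We give them in the form required by our boundary conditions.

For a finite graph and numbers $k_e\in[0,1]$, let
$$\mathsf Z(k):=\sum_{s}\prod_ek_e^{\mathbf 1\{s\text{ is not constant on }e\}},$$
where $s$ runs over $\pm1$-valued functions on the vertices. This function is non-decreasing in $k$. By the second Griffiths inequality it is log-supermodular, that is, $\mathsf Z(k\vee k')\mathsf Z(k\wedge k')\ge\mathsf Z(k)\mathsf Z(k')$.

We also use two standard facts. The FK-Ising measure is positively associated and increasing in its edge weights. And if $X$ is positively associated, while $Y$ given $X$ is positively associated and stochastically increasing in $X$, then $(X,Y)$ is positively associated.

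*Proof of Lemma 3.1.* Work in $D'$, and put $H:=|h|$. The signs of two adjacent cells can differ only if $H$ vanishes on their common edge. Summing over the signs, we find that the weight of $H$ is proportional to
$$\mathsf Z(k(H))\prod_e\mathbf c^{\mathbf 1\{H\text{ constant on }e\}+\mathbf 1\{H\text{ constant on }e^*\}}.$$
Here $\mathsf Z$ is taken on the graph of cells, and $k_e(H):=\mathbf c^{-1}\mathbf 1\{H=0\text{ on }e\}$.

Each indicator in the exponent equals $1-|H(x)-H(y)|/2$, which is supermodular. Moreover, $k(H\vee H')=k(H)\wedge k(H')$ and $k(H\wedge H')\ge k(H)\vee k(H')$. So $H$ satisfies the FKG lattice condition.

Let $\xi$ be the set of inner edges other than the open ones of height zero, and regard its elements as bonds between cells. By (3.1), given $H$, the set $\xi$ is an FK-Ising configuration. It has weight $\mathbf c-1$ on the edges where $H=0$, and all other edges are present. Thus $(H,\xi)$ is positively associated. Given $(H,\xi)$, the signs of the clusters of $\xi$ are independent and symmetric.

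Now condition on the decreasing event that $\xi$ contains only inner edges of $D$. This gives $P_D$ in $D$, together with independent values $\pm1$ on the remaining cells. The first claim follows. For the second, note that
$$E[e^{\langle h,\rho\rangle}\mid H,\xi]=\prod_{\text{clusters }Q}\cosh\langle H,\rho\mathbf 1_Q\rangle,$$
where an even vertex with $H>0$ is counted in the cluster of its four cells. This is increasing in $(H,\xi)$, because $\cosh(a+b)\ge\cosh a\cosh b$ for $a,b\ge0$. $\square$

*Proof of Lemma 3.2.* Take $x=0$. Under $P_{\Lambda_{2n}}$ the boundary values on the square are bounded by one. By Theorem B.2, with probability at least $2p$ there is a circuit around $[-n,n]^2$ on which $|h|\ge b+1$. By Lemma 3.1 the same holds under $P_D$. By symmetry, with probability at least $p$ there is such a circuit with $h\ge b+1$.

Call a node *shielded* if it contains $\Lambda_{n-1}$, and every path of cells from $\Lambda_{n-1}$ to its complement visits a cell of the node with $h\ge b+1$. A path of diagonal steps can cross the circuit only at a cell, so the root is shielded.

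If a shielded node has level at most $b-2$, its set $O$ contains no cell of the node with $h\ge b+1$. Therefore $\Lambda_{n-1}$ lies in a child, and this child is shielded. The tree is finite and levels change by two, so some shielded node has level $b$. $\square$

*Proof of Lemma 3.3.* Work first in a large box that contains $D$ and $\Lambda_{2R}(x)$. Put $\sigma:=(-1)^{h/2}$ on even vertices, and let $\omega^\pm$ be the set of open edges on which $\sigma=\pm1$.

In a box, $h$ is determined by its values modulo four. Sum (3.1) over these values on the cells and use Euler's formula. The pair $(\sigma,\omega)$ then has weight proportional to
$$2^{\#\text{clusters of }\omega}\prod_e\Bigl[2\cdot\mathbf 1\{e\text{ open},\ \sigma\text{ constant on }e\}+(\mathbf c-1)^{\mathbf 1\{\sigma\text{ constant on }e\}}\mathbf 1\{e\text{ closed}\}\Bigr].$$

Condition on $\sigma$ on any set of vertices, and on $\omega$ on the edges with both ends in that set. Let $E^\pm(\sigma)$ be the set of remaining edges whose ends both have spin $\pm1$. Given $\sigma$, the sets $\omega^\pm$ are independent FK-Ising configurations on $E^\pm(\sigma)$. The weight of $\sigma$ is proportional to $z(E^+(\sigma))\,z(E^-(\sigma))$, where
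$$z(E):=\Bigl\langle\prod_{\{u,v\}\in E}(\mathbf c+s_us_v)\Bigr\rangle.$$
The average is over independent signs $s$, one for each cluster of the frozen open edges. By the Griffiths inequalities, $z$ is non-decreasing and log-supermodular. So $\sigma$ satisfies the FKG lattice condition, and $(\sigma,\omega^+,-\omega^-)$ is positively associated under every such conditioning.

Let $F_n$ be the increasing event that some disc between $\Lambda_{n-1}(x)$ and $\Lambda_{2n}(x)$ has all its boundary edges in $\omega^+$. Condition as above on all even vertices except the corners of the cells of $\Lambda_{2n}(x)$. Then condition further on the decreasing event that the boundary of $\Lambda_{2n}(x)$ lies in $\omega^-$. The second conditioning can only lower the probability of $F_n$. It also makes $\Lambda_{2n}(x)$ a fenced disc with level $2$ modulo four. By Lemma 3.2 with $b=2$, the conditional probability of $F_n$ is at least $p$ for large $n$.

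Apply this successively at scales that decrease by a factor of four. The probability that no disc between $\Lambda_r(x)$ and $\Lambda_R(x)$ has its boundary in $\omega^+$ is at most $C(r/R)^\kappa$.

Finally, the complement of $D$ is connected. Hence $P_D$ arises by conditioning on the increasing event that all edges not inner to $D$ lie in $\omega^+$. The bound therefore holds under $P_D$. $\square$

*Proof of Lemma 3.4.* Use the coordinates $\phi:=\lfloor h/2\rfloor\in\mathbb Z$. The weight has the form $\exp\{-\sum V_{xy}(\phi_x-\phi_y)\}$ with convex functions $V_{xy}$. They impose the nearest-neighbor constraints and equal $|\cdot|\log\mathbf c$ on the diagonals.

Given $\phi$ and $\phi'$, let $\phi^-$ and $\phi^+$ be their midpoint rounded down and up. The increments $\phi^\pm_x-\phi^\pm_y$ have the same sum as those of $\phi$ and $\phi'$, and they differ by at most one. By convexity, the product of the weights of $\phi^\pm$ is at least that of $\phi$ and $\phi'$. Theorem B.3 then gives $P_D(A)P_D(A')\le P_D(A'')^2$, whenever $A''$ contains both rounded midpoints of every pair in $A\times A'$.

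Rounding changes $h$ by at most one at each vertex. Taking $A=\{X\ge0\}$, which has probability at least $1/2$, and $A'=\{X\ge2s+4\}$ gives the first claim.

The events that define $\varphi(t)$ are given by upper bounds on the coordinates of $\phi$ and at most one equality. All these integer constraints shift by one when $t$ changes by two. So the rounded midpoints of configurations for $t-2$ and $t+2$ satisfy the constraints for $t$. $\square$

## Appendix B: Results used from the literature

**Theorem B.1 (Full-plane limit).** *Let $1\le\mathbf c\le2$. As $n\to\infty$, the gradient of $h$ under $P_{\Lambda_n}$ converges locally to the slope-zero state $\mathbb P$. If $f$ is smooth and compactly supported with $\int f=0$, then under $\mathbb P$, as $r\to\infty$, the variable $\int h(\lfloor ry\rfloor)f(y)\,dy$ converges in law to a centered normal variable with variance $-g\iint f(y)f(z)\log|y-z|\,dy\,dz$.*

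The slope-zero state can be obtained either from flat boundary conditions or from balanced tori; see [13, 15]. The Gaussian limit is from [13] for $\sqrt3\le\mathbf c\le2$ and from [21] for the whole range. Both are preprints, and for $\mathbf c<\sqrt3$, including Corollary 2.2, our results depend on [21]. Theorem B.1 is used only in Lemma 4.1 and Proposition 4.2.

**Theorem B.2 (High circuits, [12]).** *Let $1\le\mathbf c\le2$ and $k\ge1$. There are $p>0$ and $n_0$ such that the following holds for $n\ge n_0$. Consider the model on $[-2n,2n]^2$ with any admissible boundary values bounded by one. With probability at least $p$, there is a nearest-neighbor circuit surrounding $[-n,n]^2$ on which $h\ge k$.*

**Theorem B.3 (Discrete Prékopa–Leindler inequality, [17, 18]).** *Suppose $f_1,\dots,f_4:\mathbb Z^d\to[0,\infty)$ satisfy*
$$f_1(x)f_2(y)\le f_3\bigl(\lfloor\tfrac{x+y}2\rfloor\bigr)\,f_4\bigl(\lceil\tfrac{x+y}2\rceil\bigr),\qquad x,y\in\mathbb Z^d.$$
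*Then $\sum f_1\sum f_2\le\sum f_3\sum f_4$.*
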